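\documentclass[12pt]{amsart}
\usepackage{amssymb}

\def\NN{{\mathbb N}}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\RR{{\mathbb R}}
\def\QQ{{\mathbb Q}}
\def\EE{{\mathbf E}}
\def\cA{\mathcal{A}}
\def\fm{\mathfrak{m}}
\def\one{\mathbf{1}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}

\begin{document}

\title[K-stability of complete intersections]{K-stability of complete
intersections with small singular locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a multidegree other than $(2,\ldots,2)$. We prove that a complete
intersection of this multidegree, whose dimension is large compared with that
of its singular locus, is K-stable unless a linear section of small codimension
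is a cone with vertex at a singular point. In particular, the smooth ones of
large dimension admit K\"ahler--Einstein metrics.

For equal degrees we deduce the asymptotic codimension of the locus that is not
K-stable. We also show that for hypersurfaces of degree $d\geq 6$ with isolated
singularities, GIT semistability fails to imply K-semistability in every large
dimension.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X\subset\PP^{n+c}$ be a complex complete intersection of dimension $n$ and
multidegree $2\leq d_1\leq\cdots\leq d_c$. Put $\sigma=\sum_j(d_j-1)$ and
$r=n+1-\sigma$, so that $-K_X=rH$ for the hyperplane class $H$. When $r>0$, one
expects $X$ to be K-stable if it is smooth and not a quadric. For hypersurfaces
this is the first problem in the list \cite{XZ}. The next one asks for a
description of the K-moduli space, and so involves deciding which singular
hypersurfaces are K-stable.

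We recall the criterion that we use. For a prime divisor $E$ over a normal $X$,
let $A(E)$ be its log discrepancy, and let
$$S(E)=\lim_{m\to\infty}\frac{1}{m\,h^0(mH)}\sum_i\ord_E(\xi_i)>0,$$
where $(\xi_i)$ is a basis of $H^0(X,mH)$ compatible with the filtration by
$\ord_E$. By \cite{Fu1}, \cite{Li} and \cite{BX}, $X$ is a K-stable klt Fano
variety if and only if $A(E)>rS(E)$ for all $E$. It then carries a
K\"ahler--Einstein metric (\cite{CDS}, \cite{Ti}, \cite{LXZ}).

Most results about all smooth members of a family concern small index or small
degree. Hypersurfaces are K-stable if $r=1$ \cite{Fu2} or $n\geq r^3$ \cite{AZ},
and the preprint \cite{KLX} treats quartics and the range $n\geq 4r$. For
complete intersections of index one, see \cite{Zh}. K-stability agrees with GIT
stability for intersections of two quadrics \cite{SS} and for cubics of
dimension at most four (\cite{LX}, \cite{Liu}). Cubics of any dimension reduce
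to the ordinary double point gap conjecture, a proof of which is announced in
\cite{OA}. In arbitrary multidegree, K-stability of the \emph{general} member
was proved recently in \cite{CDG} (see also \cite{Hu}).

We consider here the case of large dimension, and we allow singularities. Call
$p\in X$ a \emph{$k$-cone point} if there are a linear subspace
$\Lambda\ni p$ of codimension at most $k$ and generators $g_1,\ldots,g_c$ of
the ideal of $X$ such that every $g_j|_\Lambda$ is invariant under translation
by $p$. In that case $X\cap\Lambda$ is a cone with vertex $p$.

\begin{theorem}\label{stable}
For every multidegree with $d_c\geq3$ there is an integer $C$ with the following
property. Let $X$ be a complete intersection of this multidegree, and let
$s\geq-1$ be the dimension of its singular locus. If $n\geq C(s+2)$ and no
singular point of $X$ is a $C(s+2)$-cone point, then $X$ is a K-stable Fano
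variety.
\end{theorem}

\begin{corollary}\label{examples}
Fix a multidegree with $d_c\geq3$. For $n\gg0$, the following are K-stable:
\begin{enumerate}
\item every smooth $X$;
\item every $X$ with only nodes, if $d_1\geq3$;
\item every hypersurface with only ordinary multiple points that is not a cone.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{codim}
Fix $c\geq1$ and $d\geq3$. Among the $c$-tuples of forms of degree $d$ on
$\PP^{n+c}$, those which do not define a K-stable Fano complete intersection
form a set of codimension $(c+o(1))\,n^{d-1}/(d-1)!$.
\end{corollary}

A K-semistable Fano hypersurface is GIT semistable \cite{PT}. One could hope
that the converse holds in large dimension when the singular locus is small.
This would settle the cases excluded from Theorem~\ref{stable}, but it is false.

\begin{theorem}\label{git}
For every $d\geq6$ and every $n\gg0$, there is a hypersurface of degree $d$ and
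dimension $n$ with isolated canonical singularities which is GIT semistable and
not K-semistable.
\end{theorem}

The constant $C$ is effective but very large. The problem for smooth complete
intersections of small dimension remains open, and we do not decide whether
Theorem~\ref{git} extends to $d=4,5$.

\smallskip

The proof of Theorem~\ref{stable} goes as follows. We view $\ord_E$ as the Gauss
valuation of a polydisc in $X$ over the field of Puiseux series. Shrinking the
polydisc, we reduce to the case when it is linear in all but boundedly many
directions. We then find $c$ lines through its center, the $j$-th with contact of
order $d_j$. Shrinking further, with weights adapted to these lines, degenerates
$X$ to the toric variety $T_j^{d_j}=x_0^{d_j-1}Y_j$. This bounds $A(E)-rS(E)$
from below by a Hilbert--Mumford weight plus a term measuring the failure of
linearity. That term has a coefficient of order $n$, so it absorbs the errors
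made in estimating the weight.

Several ingredients have known models. The use of leading exponents comes from
Okounkov bodies and Chebyshev transforms (\cite{LM}, \cite{WN}).
Lemma~\ref{points} combines the counting argument of \cite{Fu3} with the Gibbsvariational inequality. The choice of the lines and Lemma~\ref{large} follow the
diagonalization method of Brauer and Birch \cite{Bi} and dimension counts of the
kind in \cite{HMP}. Hilbert--Mumford inequalities for smooth complete
intersections were proved by Benoist \cite{Be}, and we pair small and large
weights in the same spirit.

\section{From divisors to linear weights}

Put $N=n+c$ and $V=d_1\cdots d_c$. A \emph{constant} is a positive number
depending only on the multidegree. We assume that $n/(s+2)$ exceeds a large
constant; in particular $X$ is normal and $r\geq(n+1)/2$. Let
$I=(f_1,\ldots,f_c)$ be the ideal of $X$, $\fm$ the irrelevant ideal,
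$R=\CC[x_0,\ldots,x_N]/I$, and $h_m=\dim R_m\sim Vm^n/n!$.

This section is devoted to the following statement.

\begin{theorem}\label{main}
There are constants $\epsilon$, $C_0$ and an integer constant $K_0\geq\sigma$
such that the following holds with $K=K_0+s+1$. For every prime divisor $E$ over
$X$ there are numbers $0=w_0\leq\cdots\leq w_N$, $\mu_1,\ldots,\mu_c$ and
$\vartheta\geq0$, not all zero, with these properties.
\begin{enumerate}
\item $(n+1)\bigl(A(E)-rS(E)\bigr)\geq
\sigma\bigl(\sum w_i-\sum\mu_j\bigr)-r\sum(1-\frac1{d_j})\mu_j
+\epsilon n\vartheta$.
\item $\mu_j\leq(d_j-1)w_i+w_l$ whenever $i+l\geq N+K$.
\item There are homogeneous coordinates $x_i$ and generators $g_j$ of $I$, of
degrees $d_j$, such that if $x_i$ is given weight $w_i$, the least weights $m_j$
of the monomials in $g_j$ satisfy $\sum m_j\geq\sum\mu_j-C_0\vartheta$.
Moreover, {\rm(2)} also holds with $m_j$ in place of $\mu_j$.
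\end{enumerate}
\end{theorem}

We begin with a lemma on lattice points. Let $\Gamma_m\subset\NN^n$ be sets with
$\#\Gamma_m=h_m$ and $\Gamma_1+\Gamma_m\subseteq\Gamma_{m+1}$. For a function
$\psi\geq0$ on $\RR_{\geq0}^n$ put
$$[\psi]=\liminf_{m\to\infty}\frac{n+1}{mh_m}\sum_{\alpha\in\Gamma_m}\psi(\alpha).$$
We identify $b\in\RR^n_{>0}$ with the function $\langle b,\cdot\rangle$, and
write $\one=(1,\ldots,1)$ and $|\alpha|=\langle\one,\alpha\rangle$. An exponent
$\alpha$ is \emph{nonlinear} if $|\alpha|\geq2$.

\begin{lemma}\label{points}
{\rm(a)} If $V\prod b_i\geq1$, $\gamma\in\Gamma_1$ and
$k=\langle b,\gamma\rangle\geq1$, then $[b]\geq n+k-1-\log k$.

{\rm(b)} For every $\kappa>0$ there is $e$, depending only on $\kappa$, such that
$[\one]\geq n+\kappa$ whenever $\Gamma_1$ has more than $e$ nonlinear elements.
\end{lemma}

\begin{proof}
For $0\neq\gamma\in\NN^n$ let
$\chi_\gamma(\alpha)=\min_{\gamma_i>0}\alpha_i/\gamma_i$. If
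$\gamma\leq\gamma'\in\Gamma_1$ coordinatewise, then $\Gamma_m$ contains
$j\gamma'+\Gamma_{m-j}$ for all $j\leq m$. Hence
$\sum_{\Gamma_m}\chi_\gamma\geq\sum_{j\geq1}h_{m-j}$, and $[\chi_\gamma]\geq1$.

Let $\psi$ be continuous, homogeneous of degree one and positive away from $0$,
and put $Z=\int e^{-\psi}$. The number of $\alpha\in\NN^n$ with
$\psi(\alpha)\leq T$ is asymptotic to $ZT^n/n!$. Summing the $h_m$ smallest
values of $\psi$ gives $[\psi]\geq n(V/Z)^{1/n}\geq n+\log(V/Z)$.

Suppose now that each of $\gamma_1,\ldots,\gamma_p$ is dominated by an element
of $\Gamma_1$, that $\lambda\geq0$, and that
$\psi=b-\lambda\sum\chi_{\gamma_i}$ is positive away from $0$. If
$V\prod b_i\geq1$, the two estimates give
\begin{equation}\label{gibbs}
[b]\geq n+p\lambda-\log\EE\exp\Bigl(\lambda\sum_i\chi_{\gamma_i}\Bigr),
\end{equation}
where $\EE$ is the expectation for the density $\prod b_ie^{-b_i\alpha_i}$.
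For this density $\chi_\gamma$ is exponentially distributed with parameter
$\langle b,\gamma\rangle$. Taking $p=1$ and $\lambda=k-1$ proves (a).

For (b), assume that $[\one]<n+\kappa$. By (a), $|\gamma|$ is bounded on
$\Gamma_1$ in terms of $\kappa$. Let $\Sigma$ be the set of exponents with
$|\gamma|=2$ that are dominated by an element of $\Gamma_1$. If $p$ of them have
disjoint supports, then (\ref{gibbs}) with $\lambda=1$ gives
$\kappa>p(1-\log2)$.

Suppose next that $p\geq4$ elements of $\Sigma$ have two-element supports
containing a common index. Take $\lambda=p^{-1/2}$. The expectation in
(\ref{gibbs}) equals
$$\int_0^\infty e^{-a}\Bigl(\frac{1-\lambda e^{-(1-\lambda)a}}{1-\lambda}\Bigr)^p da
\leq\int_0^\infty\frac{e^{-a}\exp(-p\lambda e^{-a})}{(1-\lambda)^{p}}\,da
\leq\frac{e^{p\lambda+1}}{p\lambda},$$
because $-\log(1-\lambda)\leq\lambda+\lambda^2$. Hence
$\kappa>\frac12\log p-1$.

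Every element of $\Sigma$ meets the support of a maximal disjoint family, so
these two bounds together bound $\#\Sigma$. A nonlinear element of $\Gamma_1$ is
supported in the union of the supports of the elements of $\Sigma$, and (b)
follows.
\end{proof}

Let $L=\bigcup_q\CC((t^{1/q}))$, with valuation $\val$ and valuation ring $O$.
A bar denotes reduction modulo the maximal ideal of $O$.

\begin{lemma}\label{large}
Given $d\geq2$ and $k\geq0$, there is $K(d,k)$ with the following property. Let
$f\in O[x_0,\ldots,x_N]$ be a form of degree $d$ such that the cone
$\{\nabla\bar f=0\}$ has dimension at most $\nu$. Let $p_1,\ldots,p_k$ be forms
over $L$ of positive degrees less than $d$, and let $w_0\leq\cdots\leq w_N$ be
rational. If $i+l\geq N+K(d,k)+\nu$, then $p_1,\ldots,p_k$ have a common zero
$u\in L^{N+1}$ with $\val x_a(u)\geq w_a$ for all $a$ and
$$\val f(u)\leq(d-1)w_i+w_l.$$
\end{lemma}

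\begin{proof}
Put $q=2^{d-1}k+1$, $b=\binom{q+d-2}{d-1}$ and $K(d,k)=qb+b$. Let $U$ and $U'$
be spanned by the first $i+1$ and $l+1$ basis vectors. Let
$Z\subseteq U^q\times U'^q$ be the cone of tuples
$(u_1,\ldots,u_q,y_1,\ldots,y_q)$ on whose span $p_1,\ldots,p_k$ vanish. It is
defined by at most $k\binom{2q+d-2}{d-1}\leq2^{d-1}kb<qb$ equations. The
reductions of its $O$-points form a cone $\bar Z$ of the same dimension, namely
the special fiber of its flat closure.

Let $T$ be the polarization of $f$, and suppose that the conclusion fails.
Apply this to all complex linear combinations of the vectors $t^{w_i}u_a$ and
$t^{w_l}y_a$, for an $O$-point of $Z$. We find that $\bar Z$ lies in
$$Y=\{\bar T(u^\beta,y_a)=0\text{ for all }a\leq q\text{ and }
\beta\in\NN^q,\ |\beta|=d-1\}.$$
It is therefore enough to show that $Y$ has codimension at least $qb$.

Let $Y_0\subseteq\bar U^q$ be the locus where the $b$ linear forms
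$\bar T(u^\beta,\cdot)$ on $\bar U'$ are dependent. Outside $Y_0$ the fibers of
$Y$ have codimension $qb$. Fix $(c_\beta)\neq0$, and consider the cone where
$\sum c_\beta\bar T(u^\beta,\cdot)$ vanishes on $\bar U'$. Choose $a\in\CC^q$
with $\sum c_\beta a^\beta\neq0$. This cone meets the linear subspace
$\{(a_1u,\ldots,a_qu)\}$ in
$$\{u\in\bar U\mid\partial_0\bar f(u)=\cdots=\partial_l\bar f(u)=0\},$$
which has dimension at most $\nu+N-l$. So its codimension is at least
$i+1+l-N-\nu>qb+b$. Letting $(c_\beta)$ vary, we see that $Y_0$ has codimension
greater than $qb$.
\end{proof}

If $\bar f$ is part of a minimal system of generators of $I$, then its singular
locus meets $X$ only at singular points of $X$. In that case we may take
$\nu=s+c+1$.

\smallskip

Let $\cA=\bigcup_q\CC[[t^{1/q},z_1,\ldots,z_n]]$. A \emph{polydisc} is a vector
$\phi\in\cA^{N+1}$ with $\phi_0=1$ and $f_j(\phi)=0$, such that $\phi(0)$ is a
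smooth point of $X_L$ and $d\phi(0)$ is an isomorphism onto the tangent space.
Let $\omega$ be the generator of $K_X$ on $\{x_0=1\}$ given by
$\omega\wedge df_1\wedge\cdots\wedge df_c=dx_1\wedge\cdots\wedge dx_N$. We
define $A(\phi)$ as the valuation of
$\phi^*\omega/(dz_1\wedge\cdots\wedge dz_n)$ at $z=0$.

Substitution of $\phi$ embeds $R_m\otimes L$ in $\cA[1/t]$. For
$g=\sum g_\alpha z^\alpha$ and $a\in\RR^n_{\geq0}$, put
$v_a(g)=\min_\alpha(\val g_\alpha+\langle a,\alpha\rangle)$. Given an $O$-basis
$(\xi_i)$ of $R_m\otimes O$, define
\begin{equation}\label{defG}
G_m(a)=\min_{\Gamma}\Bigl(\val\det(\xi_{i,\alpha})_{i,\,\alpha\in\Gamma}
+\sum_{\alpha\in\Gamma}\langle a,\alpha\rangle\Bigr),
\end{equation}
where $\Gamma$ runs over the subsets of $\NN^n$ with $h_m$ elements. Let
$S(\phi)=\limsup G_m(0)/(mh_m)$.

Fix $b\in\QQ^n_{>0}$ and $\rho\geq0$. The \emph{leading exponent} of $g\neq0$ is
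the $\alpha$ for which
$(\val g_\alpha+\rho\langle b,\alpha\rangle,\langle b,\alpha\rangle,\alpha)$ is
lexicographically least. It is additive on products. Let $\Gamma_m(\rho)$ be the
set of leading exponents of elements of $R_m\otimes L$.

\begin{lemma}\label{leading}
The set $\Gamma_m(\rho)$ has $h_m$ elements and attains the minimum in
$G_m(\rho b)$. It is constant on each of finitely many intervals
$[\rho',\rho'')$, with $\rho'$ rational, which cover $[0,\infty)$, and
\begin{equation}\label{integral}
G_m(\rho_1b)=G_m(0)+\int_0^{\rho_1}\sum_{\alpha\in\Gamma_m(\rho)}
\langle b,\alpha\rangle\,d\rho.
\end{equation}
Moreover, the lattice $\{g\in R_m\otimes L\mid v_0(g)\geq0\}$ has a basis dual
to the coefficients indexed by $\Gamma_m(0)$, and $G_m(0)$ is the valuation of
the determinant of $(\xi_i)$ in any basis of this lattice.
\end{lemma}

\begin{proof}
Among the sets $\Gamma$ attaining $G_m(\rho b)$, choose one that minimizes first
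$\sum\langle b,\alpha\rangle$ and then $\sum\alpha$ lexicographically. Let
$(g^\alpha)_{\alpha\in\Gamma}$ be the basis of $R_m\otimes L$ dual to the
coefficients indexed by $\Gamma$. By Cramer's rule, the coefficient of $z^\beta$
in $g^\alpha$ is, up to sign, the ratio of the determinants for
$\Gamma\cup\{\beta\}\setminus\{\alpha\}$ and for $\Gamma$. By minimality,
$g^\alpha$ has leading exponent $\alpha$. Thus $\Gamma=\Gamma_m(\rho)$, and the
case $\rho=0$ gives the last assertion.

The affine functions of $\rho$ in (\ref{defG}) have slopes and constant terms in
$\frac1q\NN$ for some $q$. By Dickson's lemma, $G_m(\rho b)$ is the minimum of
finitely many of them. The remaining assertions follow from our description of
$\Gamma_m(\rho)$.
\end{proof}

In particular, Lemma~\ref{points} applies to the sets $\Gamma_m(\rho)$. We write
$[\,\cdot\,]_\rho$ for the corresponding mean.

Let $M(\phi)$ be the lattice of linear forms with $v_0\geq0$. It is the direct
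sum of $Ox_0$ and the lattice $M^+$ of its elements vanishing at $\phi(0)$.
After a change of coordinates in $GL_{N+1}(O)$ fixing $x_0$, the forms
$t^{-w_i}x_i$, $i\geq1$, are a basis of $M^+$, where $0=w_0\leq\cdots\leq w_N$.
We call the $w_i$ the \emph{weights} of $\phi$.

\begin{proposition}\label{toric}
Let $e\geq c$ be an integer constant. There are constants $K_0$, $C_1$,
$\epsilon_1$ with the following property. Let $\phi$ be a polydisc with weights
$w_i$ such that $\Gamma_1(0)$, formed with $b=\one$, has at most $e$ nonlinear
elements. Then there are $\theta\geq0$ and numbers $\mu_j$ satisfying
Theorem~\ref{main}{\rm(2)} such that:
\begin{enumerate}
\item[(a)] $A(\phi)=\sum w_i+\theta-\sum\mu_j$.
\item[(b)] $(n+1)S(\phi)\leq A(\phi)+\sum(1-\frac1{d_j})\mu_j-\epsilon_1\theta$.
\item[(c)] There are forms $P_j\in I\otimes L$ of degrees $d_j$ whose
coefficients, in a basis of $M(\phi)$, have valuation at least $-C_1\theta$, and
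whose determinant in the basis $(f_j)$ of $(I/\fm I)\otimes L$ has valuation
$-\sum\mu_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the lines.} The set $\Gamma_1(0)$ contains $0$ and at least $N-e$
unit vectors. By Lemma~\ref{leading}, $M^+$ has a basis $\ell_1,\ldots,\ell_N$
whose first $N-e$ elements have linear parts with independent reductions. After
an invertible change of the variables $z$ over $O$, we may assume that
$\ell_i(\phi)=z_i$ for $i\leq N-e$. This does not affect $v_0$, $A(\phi)$ or
$S(\phi)$.

Let $W$ be the module of $u\in L^{N+1}$ with $x_0(u)=0$, with $\ell_i(u)\in O$
for all $i$, and with $\ell_i(u)=0$ for $i>N-e$. For $u\in W$ put
$\hat u=(\ell_1(u),\ldots,\ell_{N-e}(u),0,\ldots,0)\in O^n$. We choose
successively $u_1,\ldots,u_c$, forming part of a basis of $W$, subject to the
following condition.
\begin{itemize}
\item[$(*)$] Give the variable $a_j$ weight $1/d_j$. For $i>N-e$, the series
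$\ell_i(\phi(a_1\hat u_1+\cdots+a_c\hat u_c))$ contains no monomial of weight at
most $1$ other than the $a_j^{d_j}$.
\end{itemize}
There are fewer than $V$ nonconstant monomials $a^\alpha$ to exclude. If $j$ is
the last index with $\alpha_j>0$, the coefficient of $a^\alpha$ is a form of
degree $\alpha_j<d_j$ in $u_j$. We also require $u_j$ to lie in the $L$-span of
a complement of $u_1,\ldots,u_{j-1}$ in $W$. In all, $u_j$ must annihilate at
most $eV+e+c$ forms of degree less than $d_j$.

Apply Lemma~\ref{large} to $f_j$ and to the admissible pair $(i,l)$ minimizing
$(d_j-1)w_i+w_l$. This gives $u_j\in W$ such that $\mu_j=\val f_j(u_j)$
satisfies Theorem~\ref{main}(2), for a suitable constant $K_0$. Rescale $u_j$ to
be primitive. Then change the equations $f_k$ with $k\geq j$ and $d_k=d_j$ by an
invertible matrix over $O$, so that $f_k(u_j)=0$ for those with $k>j$. Both
operations can only decrease $\mu_j$, and $A(\phi)$ is unchanged.

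\smallskip

\emph{Step 2: the toric limit.} Change $\ell_1,\ldots,\ell_{N-e}$, together with
the corresponding $z_i$, so that they are dual to a basis of $W$ beginning with
$u_1,\ldots,u_c$. Put $T_j=\ell_j$ for $j\leq c$. Give the variables $z$ the
weights
$$b=(1/d_1,\ldots,1/d_c,1,\ldots,1),$$
so that $V\prod b_i=1$. By $(*)$, each of the $n$ series
$\ell_{c+1}(\phi),\ldots,\ell_N(\phi)$ has order at least $1$, and its part of
weight $1$ is a combination of the $n$ monomials
$z_1^{d_1},\ldots,z_c^{d_c},z_{c+1},\ldots,z_n$. Let $\Theta$ be the resulting
square matrix over $O$.

Give $x_0$ weight $0$, $T_j$ weight $1/d_j$ and the other $\ell_i$ weight $1$.
Since $f_j(\phi)=0$, the form $f_j$ has no terms of weight less than $1$, and
its part of weight $1$ is
$$\sum_kq_{jk}x_0^{d_j-d_k}T_k^{d_k}-x_0^{d_j-1}\lambda_j,$$
where $\lambda_j$ is a combination of $\ell_{c+1},\ldots,\ell_N$ and
$\lambda_j(\phi)$ has initial part $\sum_kq_{jk}z_k^{d_k}$. Here $q_{jk}=0$ if
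$d_k>d_j$, and $q_{jk}=f_j(u_k)$ if $d_k=d_j$. Hence $Q=(q_{jk})$ is triangular
for a suitable ordering of the indices, with diagonal entries of valuations
$\mu_j$.

It follows that the $z_k^{d_k}$ lie in the $L$-span of the rows of $\Theta$.
Since the linear parts of the $\ell_i(\phi)$ span all linear forms in $z$, the
matrix $\Theta$ is invertible over $L$. Put $\theta=\val\det\Theta\geq0$ and
$w^*=\sum w_i+\theta$.

Let $Y_1,\ldots,Y_c,Z_{c+1},\ldots,Z_n$ be the combinations of
$\ell_{c+1},\ldots,\ell_N$ with initial parts $z_j^{d_j}$ and $z_i$. Their
coefficients have valuation at least $-\theta$, and $\lambda_j=\sum q_{jk}Y_k$.
The determinant of $(x_1,\ldots,x_N)$ in the basis $(T,Z,Y)$ has valuation $w^*$.
At the center of the polydisc, $dT\wedge dZ$ pulls back to $dz$, and
$df_1\wedge\cdots\wedge df_c=\pm\det Q\,dY$. This proves (a).

\smallskip

\emph{Step 3: a determinant.} Let $B_m$ be the set of monomials of degree $m$ in
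$x_0,T,Z,Y$ which are divisible by no $T_j^{d_j}$. It has $h_m$ elements. Their
initial parts on the polydisc are distinct monomials $z^\alpha$ with coefficient
$1$; let $\Gamma_m^\infty$ be the set of these exponents. Thus $B_m$ is a basis
of $R_m\otimes L$, and its matrix of coefficients indexed by $\Gamma_m^\infty$
is unitriangular. If $\delta_m$ is the valuation of the determinant of $(\xi_i)$
in the basis $B_m$, then
\begin{equation}\label{upper}
G_m(\rho b)\leq\delta_m+\rho\sum_{\alpha\in\Gamma_m^\infty}\langle b,\alpha\rangle,
\qquad
\sum_{\alpha\in\Gamma_m^\infty}\langle b,\alpha\rangle\sim\frac{n}{n+1}mh_m.
\end{equation}

To compute $\delta_m$, recall that the polynomial ring is free over its subring
generated by the $f_j$. We compare three bases in degree $m$.

The products $f^\kappa\xi$, with $\kappa\in\NN^c$ and $\xi$ running through lifts
of integral homogeneous bases of $R$, are an $O$-basis of $O[x]_m$. Their
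determinant in the basis of monomials in $x_0,T,Z,Y$ therefore has valuation
$w^*\sum_{k\geq1}\dim L[x]_{m-k}$.

Next, take the products $f^\kappa g$ with $g\in B_{m-\langle\kappa,d\rangle}$.
Order the monomials first by weight, the smaller weight leading, and then
lexicographically with the $T_j$ first. Since $Q$ is triangular, we can order
the $T_j$ so that the leading term of $f_j$ is $q_{jj}T_j^{d_j}$. These products
are then triangular in the monomial basis, with determinant of valuation
$\sum_\kappa\langle\kappa,\mu\rangle h_{m-\langle\kappa,d\rangle}$.

Finally, filtering by the powers of $I$ shows that the determinant of the
$f^\kappa\xi$ in the basis of the $f^\kappa g$ has valuation
$\sum_\kappa\delta_{m-\langle\kappa,d\rangle}$.

The first valuation is the sum of the other two. Passing to generating series
and multiplying by $\prod(1-y^{d_j})$, we get
$$\sum\delta_my^m=\Bigl(\sum h_my^m\Bigr)
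\Bigl(\frac{w^*y}{1-y}-\sum_j\frac{\mu_jy^{d_j}}{1-y^{d_j}}\Bigr).$$
Hence $\delta_1=w^*$, and $(n+1)\delta_m/(mh_m)$ tends to $w^*-\sum\mu_j/d_j$.
By (\ref{integral}), (\ref{upper}) and Fatou's lemma, for every $\rho_1>0$ we
have
\begin{equation}\label{fatou}
(n+1)S(\phi)\leq w^*-\sum_j\frac{\mu_j}{d_j}
-\int_0^{\rho_1}([b]_\rho-n)\,d\rho.
\end{equation}

\smallskip

\emph{Step 4: the integral.} Let $k(\rho)$ be the maximum of
$\langle b,\gamma\rangle$ on $\Gamma_1(\rho)$. This set contains $0$, the first
$N-e$ unit vectors, and $e$ other elements. So $k(\rho)\geq1$, and the sum of the
weights of its elements is at most $n+\sum1/d_j+e(k(\rho)-1)$.

For large $\rho$ we have $\Gamma_1(\rho)=\Gamma_1^\infty$, so that
$G_1(\rho b)=w^*+\rho(n+\sum1/d_j)$. Since $G_1(0)=\sum w_i$, formula
(\ref{integral}) gives
$$\theta\leq e\int_0^\infty(k(\rho)-1)\,d\rho.$$
As $Vk(\rho)$ is an integer, Lemma~\ref{points}(a) gives
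$[b]_\rho-n\geq\epsilon_0(k(\rho)-1)$, where $\epsilon_0=1-V\log(1+1/V)>0$.
Letting $\rho_1\to\infty$ in (\ref{fatou}) and using (a), we obtain (b) with
$\epsilon_1=\epsilon_0/e$.

\smallskip

\emph{Step 5: the equations.} Expanding $T_j^{d_j}$ in the basis $B_{d_j}$ gives
a form $P_j=T_j^{d_j}-\sum_{g\in B_{d_j}}a_gg$ in $I\otimes L$. The $a_g$ are
determined by the coefficients indexed by $\Gamma^\infty_{d_j}$. This is a linear
system with integral right-hand side and matrix $1+U$, where the entries of $U$
have valuation at least $-d_j\theta$. The matrix $U$ strictly raises weights,
which lie in $\frac1V\NN\cap[0,d_j]$, so $U^{Vd_j+1}=0$. Thus
$\val a_g\geq-Vd_j^2\theta$, and the first part of (c) follows.

If $d_k=d_j$, then $P_j(u_k)$ equals $1$ for $k=j$ and $0$ otherwise. If
$d_i<d_k$, then $f_i(u_k)=0$, because $T_k^{d_i}$ has weight less than $1$. Hence
$f_j\equiv\sum_{d_k=d_j}f_j(u_k)P_k$ modulo $\fm I$, which gives the second part
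of (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
At a general point of $E$, choose local coordinates $y_1,\ldots,y_n$ with
$E=\{y_1=0\}$. We may assume that $x_0\neq0$ at the image of this point. The
substitution $y_1=t(1+z_1)$, $y_i=z_i$ for $i>1$, defines a polydisc $\phi$ with
$A(\phi)=A(E)$. If $(\xi_i)$ is a basis of $R_m$ compatible with $\ord_E$, then
the series $t^{-\ord_E(\xi_i)}\xi_i(\phi)$ are integral and have independent
reductions. Thus $S(\phi)=S(E)$. Also, $M(\phi)$ has a basis $t^{-w_i^0}x_i$,
where the $x_i$ are coordinates over $\CC$ and $w_0^0\leq\cdots\leq w^0_N$.

Take $b=\one$, and let $e\geq c$ be given by Lemma~\ref{points}(b) for
$\kappa=4\sigma+1$. For large $\rho$ the set $\Gamma_1(\rho)$ contains $0$ and
all unit vectors, so it has $c$ nonlinear elements. By Lemma~\ref{leading},
there is a least $\rho_0\geq0$ for which $\Gamma_1(\rho_0)$ has at most $e$
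nonlinear elements, and it is rational. Proposition~\ref{toric} applies to the
polydisc $\phi'(z)=\phi(t^{\rho_0}z)$. Let $w_i$, $\mu_j$, $\theta$ and $P_j$ be
the resulting data; in particular (2) holds.

Let $k(\rho)$ be the maximum of $|\gamma|$ on $\Gamma_1(\rho)$, and put
$$\theta_0=\int_0^{\rho_0}k(\rho)\,d\rho,\qquad\vartheta=\theta+\theta_0.$$
For $\rho<\rho_0$, Lemma~\ref{points} shows that $[\one]_\rho-n$ is at least
$4\sigma+1$ and at least $k(\rho)/2-1$. Averaging these bounds gives
$$\frac r{n+1}[\one]_\rho-n\geq\frac{[\one]_\rho-n}2-\sigma\geq\frac{k(\rho)}8.$$
We have $A(\phi')=A(E)+n\rho_0$. By (\ref{integral}) and Fatou's lemma,
$$A(E)-rS(E)\geq A(\phi')-rS(\phi')+\theta_0/8.$$
Together with (a) and (b) of the proposition, this proves (1). If all of $w_i$,
$\mu_j$, $\vartheta$ were zero, then $\phi'=\phi$ and (b) would give
$S(E)\leq0$, which is false.

It remains to prove (3). For a nonzero linear form $\ell$, the function
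$\rho\mapsto v_{\rho\one}(\ell)$ has slope between $0$ and $k(\rho)$. Hence
$M(\phi)\subseteq M(\phi')\subseteq t^{-\theta_0}M(\phi)$. It follows that
$w_i^0\leq w_i$, and that the coefficients of $P_j$ in the variables
$t^{-w_i^0}x_i$ have valuation at least $-C_2\vartheta$, where $C_2=C_1+d_c$.

For $g\in I_d$, let $\wt(g)$ be the least $w^0$-weight of its monomials. The
elements of $I_d\otimes L$ with integral coefficients in the variables
$t^{-w_i^0}x_i$ are spanned over $O$ by the $t^{-\wt(g)}g$, as one sees from a
basis of $I_d$ with independent initial forms. Choose a homogeneous basis of
$I/\fm I$ compatible with the filtration induced by $\wt$, and lift it to forms
$g_j$ of the largest possible weights. The classes of the $t^{C_2\vartheta}P_j$
then lie in the $O$-span of the $t^{-\wt(g_j)}g_j$. Taking determinants and using
(c), we get $\sum\wt(g_j)\geq\sum\mu_j-cC_2\vartheta$. Since $m_j\geq\wt(g_j)$,
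this is the first assertion of (3). The second is Lemma~\ref{large} for $g_j$
with $k=0$, after enlarging $K_0$.
\end{proof}

\section{K-stability of complete intersections}

We now estimate the weights provided by Theorem~\ref{main}.

\begin{proof}[Proof of Theorem~\ref{stable}]
Fix $E$ and use the notation of Theorem~\ref{main}. Put $k=(4d_c+2)K$ and
$p=\lceil(N+K)/2\rceil$. For $C$ large, no singular point of $X$ is a $k$-cone
point, and $k+K\leq p\leq N-k$. Let
$$\tau=w_p,\qquad y_l=\max(w_{N-l}-\tau,0),\qquad\eta_j=d_j\tau-\mu_j.$$
The $y_l$ are nonincreasing, and $\eta_j\geq0$ by (2). Put
$$\eta=\sum_j\eta_j,\qquad\zeta=\min_j\frac{\eta_j}{d_j-1},\qquad
\delta=\eta+C_0\vartheta.$$
Give $x_i$ the shifted weight $w_i-\tau$. By (3), the numbers $m_j-d_j\tau$ are
nonpositive and have sum at least $-\delta$. So every monomial of every $g_j$ has
shifted weight at least $-\delta$.

We claim that
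\begin{equation}\label{low}
\tau-w_i\leq\tfrac12y_i+d_cy_k+\delta\qquad\text{for }0\leq i<2K.
\end{equation}
Suppose that this fails for some $i$, and let
$\Pi=\{x_{i+1}=\cdots=x_N=0\}\simeq\PP^i$. A monomial of degree $d_j$ which
involves one of $x_0,\ldots,x_i$ and none of the last $k$ variables has shifted
weight less than $-\delta$, so it does not occur in $g_j$. Hence
$\Pi\subseteq X$, and every point of $\Pi$ is a $k$-cone point. By hypothesis $X$
is smooth along $\Pi$, so $\nabla g_c$ has no zero on $\Pi$.

On the other hand, let $l\leq N-i$. Since $d_c\geq3$, the product of $x_l$ with
a monomial of degree $d_c-1$ in $x_0,\ldots,x_i$ has shifted weight at most
$y_i-2(\tau-w_i)<-\delta$. Thus at most $i$ partial derivatives of $g_c$ are
nonzero on $\Pi$, and they have a common zero. This contradiction proves
(\ref{low}).

For $i\geq K$, (2) gives $(d_j-1)(\tau-w_i)\leq y_{i-K}+\eta_j$ for all $j$.
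We use this in the form
$$\tau-w_i\leq\begin{cases}
\frac12y_{i-K}+\delta&\text{for }2K\leq i<k+K,\\
y_{i-K}+\zeta&\text{for }k+K\leq i<p.\end{cases}$$
Subtract these inequalities and (\ref{low}) from
$\sum_{i\geq p}(w_i-\tau)=\sum_ly_l$. Leaving aside the term $-2Kd_cy_k$, every
$y_l$ retains a nonnegative coefficient, which is $\frac12$ for $l<K$ and for
$2K\leq l<k$. The latter terms cancel $-2Kd_cy_k$, as $k-2K=4Kd_c$. Moreover
$p-k-K\leq r/2$, because $K\geq\sigma\geq c$. Therefore
\begin{equation}\label{sum}
\sum_{i=0}^N(w_i-\tau)\geq\frac{y_0}2-(k+K)\delta-\frac r2\zeta.
\end{equation}

Write $\eta_j=(d_j-1)\zeta+\eta'_j$, with $\eta_j'\geq0$. Using $d_c\geq3$
again, we have
\begin{equation}\label{eta}
\sum_j\Bigl(1-\frac1{d_j}\Bigr)\eta_j-\frac\sigma2\zeta
\geq\frac\zeta3+\frac12\sum_j\eta'_j\geq\frac\eta{3\sigma}.
\end{equation}
Now $\sum w_i-\sum\mu_j=r\tau+\sum(w_i-\tau)+\eta$, so the terms in $\tau$
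cancel in Theorem~\ref{main}(1). By (\ref{sum}) and (\ref{eta}),
$$(n+1)\bigl(A(E)-rS(E)\bigr)\geq
y_0+\frac r{3\sigma}\eta+\epsilon n\vartheta-\sigma(k+K)(\eta+C_0\vartheta).$$
For $C$ large, the right-hand side is at least $y_0+\eta+\vartheta$. If this sum
were zero, then (\ref{low}) for $i=0$ would give $\tau=0$, and all of $w_i$,
$\mu_j$, $\vartheta$ would vanish. Hence $A(E)>rS(E)$ for every $E$, and $X$ is
klt and K-stable.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{examples}]
Part (1) is the case $s=-1$. In the other cases let $p$ be a singular $k$-cone
point, with $k=2C$. Each $g_j|_\Lambda$ vanishes to order at least $d_j$ at $p$.

In (2), the tangent cone at $p$ is defined in $T_pX$ by the quadratic part of a
linear combination of the dehomogenized $g_j$. This quadric vanishes on
$T_pX\cap\Lambda$, so its rank is at most $2k$. Thus $p$ is not a node for large
$n$.

In (3), the multiplicity at $p$ is less than $d_1$, since $X$ is not a cone. The
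equation of the tangent cone then vanishes on a subspace of codimension at most
$k$, so its projectivization is singular for large $n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{codim}]
Cones have infinite automorphism group, so they are not K-stable. This gives the
upper bound for the codimension.

For the lower bound, note first that the forms of degree $d$ whose singular
locus has dimension at least $a$ have codimension at least $\binom{a+d}d$.
Indeed, let $f$ be general in a component of this set. Differentiating
$f_t(x_t)=0$ along families of singular points shows that the tangent vectors to
the component at $f$ vanish on a fixed variety of dimension at least $a$.

Fix a small $\varepsilon>0$. If the Jacobian matrix of a tuple drops rank in
dimension at least $\varepsilon n$, then a nontrivial combination of the forms
is singular in dimension at least $\varepsilon n-c$. Such tuples have
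codimension at least a positive multiple of $n^d$.

By Theorem~\ref{stable}, any other tuple in our set has a $k$-cone point with
$k=\lfloor C(\varepsilon n+2)\rfloor$. For fixed $(p,\Lambda)$ this imposes
$c\binom{N-k+d-1}{d-1}$ linear conditions, and $(p,\Lambda)$ depends on at most
$(k+1)N$ parameters. Since $d\geq3$, letting $\varepsilon\to0$ gives the
assertion.
\end{proof}

We finish with the examples comparing K-semistability and GIT semistability.

\begin{proof}[Proof of Theorem~\ref{git}]
Put $a=\lceil(n+2)/(2d-2)\rceil$ and $b=n+2-da\leq(d-2)a$. We use the $n+2$
variables $v_i$, $u_{i,j}$ and $x_1,\ldots,x_b$, where $1\leq i\leq a$ and
$1\leq j<d$. Let $q=\sum x_l^2$. If $d$ is even, put $k=d/2$ and $g=1$. If $d$ is
odd, put $k=(d-3)/2$ and $g=\sum x_l^3$. Consider
$$f_0=\sum_iv_iu_{i,1}\cdots u_{i,d-1}+q^kg.$$

Each summand is GIT semistable in its own variables; for the last one this holds
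because Hilbert--Mumford weights add under products. It follows that $f_0$ is
semistable. Indeed, an optimal destabilizing flag \cite{Ke} would be invariant
under multiplication of each block of variables by $d$-th roots of unity. It
would then come from a one-parameter subgroup preserving the blocks. The least
weight of $f_0$ for such a subgroup is at most $d$ times the mean weight of every
block, so it does not destabilize.

Choose an injection $\pi$ from $\{v_2,\ldots,v_a,x_1,\ldots,x_b\}$ to the set of
the $u_{i,j}$, with $\pi(v_{i+1})=u_{i,1}$. The form
$$f_1=\sum_{i,j}u_{i,j}^d+\sum_\ell\pi(\ell)\,\ell^{d-1}$$
is smooth in the variables other than $v_1$. For general $\lambda$, the
hypersurface $X=\{f_0+\lambda f_1=0\}$ is therefore GIT semistable, and its
section by $v_1=0$ is smooth. So $X$ has isolated singularities. The affine cone
over this Fano section has rational singularities. By \cite{El} so does the cone
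over $X$, and thus $X$ has canonical singularities.

Introduce a variable $y$ of degree $2$, and write the coordinate ring of $X$ as
$\CC[v,u,x,y]/(y-q,F)$, where $F$ is obtained from $f_0+\lambda f_1$ by replacing
$q^k$ with $y^k$. Assign the weights
$$\wt(x_l)=-1,\qquad\wt(y)=\frac dk-2,\qquad\wt(u_{i,j})=(d-1)^{2(a-i)+1},$$
and $\wt(v_i)=-(d-1)\wt(u_{i,1})$. The weights of the linear variables add up to
$-b$. The relation $y-q$ has initial form $-q$, of weight $-2$. The initial form
of $F$ has weight $0$ and is not divisible by the irreducible form $q$. These
initial forms are thus a regular sequence, and they define the associated graded
ring of the weight filtration. After multiplying the weights by $k$, this
filtration is that of a test configuration.

By the Koszul complex, the total weight $W_m$ in degree $m$ is a sum of terms
$\pm w\sum_{j\geq1}h_{m-je}$, one for each variable (sign $+$) and each relation
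(sign $-$) of degree $e$ and weight $w$. Since
$h_m=\frac d{n!}(m^n+\frac{nr}2m^{n-1}+\cdots)$, we have
$$\frac1{mh_m}\sum_{j\geq1}h_{m-je}
=\frac1{(n+1)e}-\frac1{2m}\Bigl(1-\frac r{(n+1)e}\Bigr)+O(m^{-2}).$$
The Donaldson--Futaki invariant is $-2$ times the coefficient of $1/m$ in
$W_m/(mh_m)$ (see \cite{BHJ}). As $r=n+2-d$, it is a positive multiple of
$$-(d-1)b+\frac d{2k}(n+d)=\frac n2\Bigl(\frac dk-(d-2)\Bigr)+O(1).$$
For $d\geq6$ we have $k(d-2)>d$, so this is negative for large $n$. Hence $X$ is
not K-semistable.
\end{proof}

\end{document}
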